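\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bm}{\boldsymbol{m}}
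\newcommand{\WT}[1]{\widetilde{#1}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Gromov-Witten classes of torus quotients]{On Gromov-Witten classes of finite quotients of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gromov-Witten classes of the quotient orbifold of an abelian variety by a finite group are cycle-valued quasimodular forms, in every dimension and genus and for all insertions. The proof encodes orbi-curves by lattice vectors and controls the resulting theta form along the boundary of the moduli space of covers. It also establishes, in cohomology, Oberdieck's quasimodularity conjecture for the universal abelian variety. For spheres with three markings the count is explicit, and it extends the formulas of Hong and Shin for elliptic $\PP^1$ orbifolds to all such quotients.
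\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Counts of holomorphic curves in Calabi-Yau spaces are expected to assemble into modular objects, but one can seldom see the modular form in the curves themselves. Quotients of an elliptic curve are an exception. Hong and Shin \cite{HS} lifted three-pointed holomorphic orbi-spheres in $\PP^1_{3,3,3}$, $\PP^1_{2,4,4}$ and $\PP^1_{2,3,6}$ to linear maps of $\C$. In this way they expressed the quantum product, apart from two structure constants which they conjectured, by the numbers of solutions of $a^2-ab+b^2=d$ and $a^2+b^2=d$. Their argument is confined to dimension one, genus zero and three markings. In this paper we remove all three restrictions.

Our targets are the orbifolds $X=[T/G]$, where $T=V/\Lambda$ is a complex torus of dimension $h$ with a polarization $\omega$, and $G$ is a finite group acting on $T$ by biholomorphisms preserving $\omega$. The group may be nonabelian, and it need not fix a point. Examples include Kummer orbifolds, hyperelliptic varieties, symmetric products of abelian varieties, and the toroidal Calabi-Yau threefolds of string theory.

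The case $h=1$ is well understood by algebraic methods. For the elliptic curve, quasimodularity is due to Okounkov-Pandharipande \cite{OP}, and at the level of cycles to Oberdieck-Pixton \cite{OPi}. For elliptic $\PP^1$ orbifolds, after the work of Satake-Takahashi \cite{ST} and Krawitz-Shen \cite{KS}, it was proved in all genera by Milanov-Ruan \cite{MR} and Shen-Zhou \cite{SZ}. Milanov-Ruan-Shen \cite{MRS} proved it at the level of cycles for the three orbifolds above. In dimension two there are results for bielliptic surfaces \cite{Bl,OW}. We know of no earlier result in all genera for general $T$ and $G$.

Our method uses no reconstruction theorem and no degeneration of the target. As in \cite{HS}, we attach a lattice vector to each map. The lattice is now indefinite, and it degenerates together with the domain curve.

For $2g-2+n>0$ and classes $\gamma_i\in H^*_{orb}(X,\C)=\big(\bigoplus_{m\in G}H^*(T^m,\C)\big)^G$, let $\CC^X_{g,d}(\gamma_1,\dots,\gamma_n)\in H^*(\Mbar_{g,n},\C)$ be the Gromov-Witten class of degree $d\in\frac1{|G|}\Z$ with respect to $\omega$. We write $\wt(\gamma)=c+k$ if $\gamma$ is supported on fixed loci $T^m$ of complex codimension $c$ and has ordinary (unshifted) degree $k$. Such classes span $H^*_{orb}(X,\C)$. Let $N_0$ be the exponent of $\Lambda^\vee/\Lambda$, where $\Lambda^\vee$ is the dual lattice with respect to $\omega$, and put $q=e^{2\pi i\tau}$.

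\begin{theorem}\label{thm:main1}
For every $X=[T/G]$ as above and all $g,n$ with $2g-2+n>0$, the series
$$\sum_{d}\CC^X_{g,d}(\gamma_1,\dots,\gamma_n)\,q^d$$
is a quasimodular form with values in $H^*(\Mbar_{g,n},\C)$, of weight
$$h(2g-2)+\sum_{i=1}^n\wt(\gamma_i),$$
for the principal congruence subgroup $\Gamma(N)$ with $N=2N_0|G|^2$.
\end{theorem}

In particular, in this stable range every series of descendant invariants of $X$ converges for $|q|<1$ and is determined by finitely many of its coefficients. The level does not depend on $g$ and $n$. It is not optimal, as \cite{SZ} shows for $h=1$.

The complex structure of $T$ may also vary. Let $\CX\to\CA_h$ be the universal principally polarized abelian variety, and $\CX^n$ its $n$-th fibre power. For $\gamma\in H^*(\CX^n,\C)$, stable maps of degree $d$ to the fibres define classes $\CC_{g,d}(\gamma)\in H^*(\Mbar_{g,n}\times\CA_h,\C)$. The space $H^*(\CX^n,\C)$ is spanned by classes satisfying $[r]^*\gamma=r^k\gamma$ for all integers $r$ and some $k$, where $[r]$ is fibrewise multiplication.

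\begin{theorem}\label{thm:main2}
For all $h\ge 1$, all $g,n$ with $2g-2+n>0$, and every $\gamma$ with $[r]^*\gamma=r^k\gamma$, the series $\sum_d\CC_{g,d}(\gamma)q^d$ is a quasimodular form for $\SL_2(\Z)$ of weight $h(2g-2)+k$, with values in $H^*(\Mbar_{g,n}\times\CA_h,\C)$.
\end{theorem}

This is the cohomological form of the quasimodularity conjecture of Oberdieck \cite[\S1.3]{Ob}, with the weight predicted there. It was known for $h=1$ \cite{OPi}. Oberdieck proved it in genus two for tautological insertions after tautological projection, and announced a conditional result for $h=2$. The basic genus one series was recently shown to be modular in cohomology by Garc\'ia, Greer and Iribar L\'opez \cite{GGI}, who also report independent proofs by Cheek-Tamura-Xia and by Yao. We do not prove the conjecture in Chow groups, nor the holomorphic anomaly equation conjectured in \cite{Ob}.

For three-pointed spheres, the lattices which contribute are definite and the answer is explicit. Write $X=[V/\Pi]$, where $1\to\Lambda\to\Pi\to G\to1$ is the group of lifts of $G$ to $V$. A class $\gamma\in H^*_{orb}(X,\C)$ is an invariant collection of constant forms $\gamma_\varphi$ on the affine spaces $V^\varphi$, for $\varphi\in\Pi$ of finite order. For a triple $\boldsymbol\varphi=(\varphi_1,\varphi_2,\varphi_3)$ of such elements, let $Z(\boldsymbol\varphi)$ be its centralizer, let $V_{\boldsymbol\varphi}$ be the subspace fixed by the three linear parts, and put $\Lambda_{\boldsymbol\varphi}=\Lambda\cap V_{\boldsymbol\varphi}$.

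\begin{theorem}\label{thm:main3}
The small quantum product of $X$ is given by
$$\sum_d\langle\gamma_1,\gamma_2,\gamma_3\rangle^X_{0,3,d}\,q^d=\sum_{[\boldsymbol\varphi]}\frac{q^{\delta(\boldsymbol\varphi)}}{[Z(\boldsymbol\varphi):\Lambda_{\boldsymbol\varphi}]}\int_{V_{\boldsymbol\varphi}/\Lambda_{\boldsymbol\varphi}}\gamma_{1,\varphi_1}\wedge\gamma_{2,\varphi_2}\wedge\gamma_{3,\varphi_3}.$$
The sum runs over conjugacy classes of triples with $\varphi_1\varphi_2\varphi_3=1$ and $\sum\age(\varphi_i)=\codim V_{\boldsymbol\varphi}$. The exponent is $\delta(\boldsymbol\varphi)=\frac12\omega(v_2-v_1,\,v_3-\varphi_2v_3)$ for any choice of $v_i\in V^{\varphi_i}$.
\end{theorem}

For $h=1$ this gives the counts of \cite{HS}, including the two conjectured ones. For abelian $G$, instanton sums of this kind have long been used in physics \cite{DFMS,HV}.

The proofs of Theorems \ref{thm:main1} and \ref{thm:main2} draw on several earlier ideas. Over the locus of smooth curves, our theta form is a version with insertions of the Kudla-Millson form \cite{KM}. Its relation to the Thom form of Mathai-Quillen \cite{MQ} is due to Garc\'ia \cite{Ga1} and Branchereau \cite{Br}. Its use for curves mapping to elliptic curves was proposed by Greer-Lian \cite{GL} and carried out in \cite{GGI}. Poisson summation along an isotropic subspace is the standard way to study theta forms at a cusp \cite{Bo,FM,Ga2}, and quasimodular boundary terms appear in \cite{EGT,GT}. What we add is an estimate at all corners of the moduli space of covers, valid in any signature (Lemma \ref{lem:tame}), and its comparison with the virtual class.

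\section{Preliminaries}

In this section, we collect the analytic notions used in Sections \ref{sec:maps} and \ref{sec:series}. Throughout, $y=\operatorname{Im}\tau$. On orbifolds we work in uniformizing charts.

\subsection{Quasimodular forms}\label{subsec:qmod}
An almost holomorphic modular form of weight $w$ for a congruence subgroup is a finite sum $\sum_jf_j(\tau)y^{-j}$, with $f_j$ holomorphic, which transforms with weight $w$ and grows at most polynomially at every cusp. Its term $f_0$ is called a quasimodular form of weight $w$ \cite{KZ}. These form a finite dimensional space. For $\SL_2(\Z)$ they are the polynomials of weight $w$ in the Eisenstein series $G_2,G_4,G_6$. A vector-valued series is quasimodular if its image under each linear functional is.

\subsection{Berezin integrals and Thom forms}\label{subsec:berezin}
Let $F\to Z$ be an oriented real vector bundle of even rank $r$. In a local frame, regard the fibre coordinates $\chi^1,\dots,\chi^r$ as odd variables and put $\xi^a=d\chi^a$. This defines a differential superalgebra
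$$\Omega^*(Z)\otimes\textstyle\bigwedge[\chi^1,\dots,\chi^r]\otimes\C[\xi^1,\dots,\xi^r].$$
A change of frame $\chi'=A\chi$ gives $\xi'=A\xi+dA\,\chi$. The \emph{leading part} of an element is its class modulo forms of positive degree on $Z$.

For an expression with Gaussian decay in $\xi$, we denote by $\int_{\chi,\xi}$ the operation of integrating over $\xi\in\R^r$ and taking the coefficient of $\chi^1\cdots\chi^r$. It does not depend on the oriented frame, because the two Jacobians cancel. It commutes with $d=d_Z+\sum\xi^a\partial/\partial\chi^a$.

Let $E=F^*$, let $s$ be the tautological section over the total space of $E$, and choose a metric $\fh$ and a connection $\nabla$ on $F$. With $\beta=\fh(\chi,\nabla\chi)$, the form
\begin{equation}\label{eq:thom}
\Th=c_r\int_{\chi,\xi}\exp\big(2\pi i\,d\langle\chi,s\rangle-d\beta\big)
\end{equation}
is closed of degree $r$. Along the fibres it is a Gaussian times a polynomial, and its fibre integral is $1$ for a constant $c_r$ depending only on $r$. This is the Thom form of \cite{MQ}, in the presentation used in topological field theory \cite{CMR}. Integrating radially from infinity gives a primitive of $\Th$ away from the zero section. Cutting it off near that section, we obtain
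\begin{equation}\label{eq:cutoff}
\Th=\Th'+d\zeta,
\end{equation}
where $\Th'$ is a Thom form supported in $\{|s|\le1\}$ and $\zeta$ decreases rapidly along the fibres.

We need one variant. Suppose that $\rho:F\to K^*$ is a surjection onto a flat bundle of even rank with a flat volume form, and put $F_0=\ker\rho$. We may impose the relations $d\rho(\chi)=0$. In a frame in which $\rho$ is constant, they say that $\xi\in F_0$. Let $\int^0_{\chi,\xi}$ denote integration over $\xi\in F_0$ and over all of $\chi$, using the volume form of $K^*$. For the same reasons as before, it is well defined and commutes with $d$.

\subsection{Tame forms}
Let $B$ be a complex orbifold and $B^\circ$ the complement of a normal crossing divisor, given locally by $\prod_et_e=0$. Write
$$\frac{1}{2\pi i}\log t_e=\theta_e+i\ell_e .$$

\begin{definition}
A smooth form on $B^\circ$ is \emph{tame} if the following holds near each point of $B$, for some $A,C,c>0$. Expand the form in $d\theta_e$, $d\ell_e$ and the differentials of the remaining coordinates. Then the coefficient of each monomial is bounded by
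\begin{equation}\label{eq:tame}
C\Big(1+\sum_e\ell_e\Big)^A\prod_{e\,:\,d\theta_e\text{ occurs}}\exp(-c\,\ell_e).
\end{equation}
\end{definition}

Smooth forms on $B$ are tame, since $dt_e=2\pi i\,t_e(d\theta_e+i\,d\ell_e)$. Products of tame forms are tame.

\begin{lemma}\label{lem:stokes}
A tame form of top degree is locally integrable on $B$. If $\Psi$ and $d\Psi$ are tame and the support of $\Psi$ is relatively compact in $B$, then $\int_{B^\circ}d\Psi=0$.
\end{lemma}

\begin{proof}
The monomial of top degree contains every $d\theta_e$, which gives the first claim. For the second, localize by a partition of unity and apply Stokes' theorem on $\{\ell_e\le R\text{ for all }e\}$. The only monomial which survives on a face $\ell_e=R$ again contains all the angular differentials. So the boundary integral is $O(R^Ae^{-cR})$.
\end{proof}

\section{Gromov-Witten theory of torus quotients}

In this section, we recall the moduli spaces and reduce Theorems \ref{thm:main1} and \ref{thm:main2} to a single statement. We treat two cases together:
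\begin{itemize}
\item[(A)] $T$ and $G$ are as in Theorem \ref{thm:main1}, and $S$ is a point;
\item[(B)] $G=1$, $S=\CA_h$, and $T$ is the varying fibre of $\CX\to S$.
\end{itemize}
Locally on $S$, the real torus $V/\Lambda$ and the form $\omega$ are constant, and only the complex structure $J$ on $V$ varies. We put $|v|^2=\omega(v,Jv)$. The group $G$ acts on $V$ and $\Lambda$ through its linear parts.

\subsection{Description of the moduli spaces}
For $\bm\in G^n$, let $\Mbar^G_{g,n}(\bm)$ be the stack of pointed admissible $G$-covers \cite{ACV,JKK}. A point is an admissible $G$-cover $\Sigma\to\Sigma/G$ of a stable $n$-pointed curve of genus $g$, together with a point $p_i\in\Sigma$ over each marking. The stabilizer of $p_i$ is generated by $m_i$, which acts on the tangent line by $e^{2\pi i/r_i}$, where $r_i$ is the order of $m_i$. The curve $\Sigma$ may be disconnected. This stack is a smooth compact orbifold. The singular curves form a normal crossing divisor, with one local equation $t_e$ for each $G$-orbit $e$ of nodes, and $t_e$ smooths the nodes in that orbit. We put $P=\bigcup_iG p_i$.

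An orbifold stable map to $X$ \cite{CR,AGV} is an equivariant holomorphic map $f:\Sigma\to T$ from such a cover, and its degree is $\frac1{|G|}\int_\Sigma f^*\omega$. Unstable components of $\Sigma/G$ cannot occur. Indeed, a sphere with at most two special points is covered by rational curves, on which $f$ is constant. In particular, descendant and ancestor classes agree.

The evaluation $f\mapsto f(p_i)$ takes values in $T^{m_i}$. The choice of the points $p_i$ is a cover of degree $\prod|G|/r_i$. So $\CC^X_{g,d}(\gamma_1,\dots,\gamma_n)$ is the sum over $\bm$ of $\prod(r_i/|G|)$ times the pushforward of $\prod ev_i^*\gamma_i\cap[\,\cdot\,]^{\vir}$.

\subsection{Reduction of the main theorems}
The class for $n=1$ with insertion $1$ is the pullback of the class for $n=0$, and pullback to $\Mbar_{g,1}$ is injective. So we may assume $n\ge1$.

Fix $\bm$, a connected component $B$ of $\Mbar^G_{g,n}(\bm)\times S$, and a connected component $T_0$ of $\prod T^{m_i}$. Let $B^\circ\subset B$ be the locus where $\Sigma$ is smooth, and let $W\to B$ be the bundle with fibre $T_0$. The tangent space of $T_0$ is $V_{\bm}=\bigoplus V^{m_i}$. Let $\CM_d\to W$ be the space of stable maps of degree $d$ with domain in $B$ and evaluation in $T_0$.

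By averaging along the fibres, every insertion is a sum of classes represented by closed forms $\gamma\in\Omega^*(S,\bigwedge^kV_{\bm}^*)$. In case (B), such a form satisfies $[r]^*\gamma=r^k\gamma$. By Poincar\'e duality, both theorems follow from the next statement.

\begin{prop}\label{prop:main}
Let $\gamma\in\Omega^*(S,\bigwedge^kV_{\bm}^*)$ be closed, and let $\alpha$ be a closed form on $B$ with compact support. Then $\sum_dq^d\int_{[\CM_d]^{\vir}}\gamma\wedge\alpha$ is a quasimodular form of weight
$$w=h(2g-2)+\sum_i\codim_\C V^{m_i}+k,$$
for $\Gamma(N)$ in case {\rm(A)} and for $\SL_2(\Z)$ in case {\rm(B)}.
\end{prop}

\section{Holomorphic orbifold maps}\label{sec:maps}

In this section, we describe $\CM_d$ as the zero locus of a section of a vector bundle. We then express its virtual class as a sum over lattice vectors.

\subsection{Lattices of homotopy classes}
For $b\in B$ with curve $\Sigma$, put
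$$\WT H=H^1(\Sigma,P;V)^G,\qquad H=H^1(\Sigma;V)^G,\qquad V_0=H^0(\Sigma;V)^G .$$
Let $\WT H_\Z$ and $H_\Z$ be the corresponding groups with coefficients in $\Lambda$. Since $P$ meets every connected component of $\Sigma$, there is an exact sequence
$$0\to V_0\to V_{\bm}\xrightarrow{\ \partial\ }\WT H\to H\to0 .$$
The spaces $K=\partial V_{\bm}\cong V_{\bm}/V_0$ form a flat bundle over all of $B$. It has a flat volume form, given by its lattice and its complex orientation.

Over $B^\circ$, the spaces $H$ and $\WT H$ are flat bundles, and
$$Q(\lambda,\lambda')=\frac1{|G|}\int_\Sigma\omega(\lambda\wedge\lambda')$$
is a nondegenerate symmetric form on $H$. It is positive definite on the space $H^+$ of holomorphic $V$-valued forms and negative definite on the space $H^-$ of antiholomorphic ones. We have $H=H^+\oplus H^-$ orthogonally, and we write $\dim_\R H^\pm=2p_\pm$. The Euler characteristic of the invariant cohomology gives
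\begin{equation}\label{eq:euler}
p_++p_--\dim_\R V_0=h(2g-2)+\sum_i\codim_\C V^{m_i}.
\end{equation}
The same integral identifies $H^1(\Sigma\setminus P;V)^G$ with the dual space $\WT H^*$, and we denote this pairing by $\langle\,,\rangle$. The restriction $\rho:\WT H^*\to K^*$ records the periods around $P$, and its kernel is $H$.

A point $x\in T_0$ extends to an equivariant map $x:P\to T$. Let $Y_{b,x}$ be the set of $\lambda\in\WT H$ such that
$$\int_c\lambda\equiv x(p')-x(p)\pmod\Lambda\quad\text{for every path $c$ from $p\in P$ to $p'\in P$}.$$

\begin{lemma}\label{lem:lattice}
The map $f\mapsto[df]$ identifies $Y_{b,x}$ with the set of homotopy classes, relative to $P$, of equivariant continuous maps $f:\Sigma\to T$ with $f|_P=x$. For $b\in B^\circ$, the image $\CL$ of $Y_{b,x}$ in $H$ is independent of $x$ and invariant under monodromy. It is a union of cosets of $M=|G|H_\Z$ in $H_\Z$. A map with class $\lambda\in\CL$ has degree $\frac12Q(\lambda,\lambda)$.
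\end{lemma}

\begin{proof}
Without equivariance, the first claim holds because $T$ is aspherical. Two homotopic maps differ by a unique $V$-valued function vanishing on $P$, so each homotopy class is an affine space. If $\lambda$ is invariant, then $G$ acts affinely on this space, and its fixed points form a nonempty affine subspace. This proves the first claim.

The set $Y_{b,x}$ is empty or a coset of $\WT H_\Z$, and $Y_{b,x+v}=Y_{b,x}+\partial v$. So $\CL$ does not depend on $x$, and it is monodromy invariant by its definition. If we lift an element of $H_\Z$ to $H^1(\Sigma,P;\Lambda)$ and sum over $G$, we see that the image of $\WT H_\Z$ contains $|G|H_\Z$. Finally, $\omega(df\wedge df)=2f^*\omega$.
\end{proof}

A class on a nodal curve propagates to nearby curves by the specialization map on $H^1(\Sigma,P)$, and to nearby $x$ by adding $\partial v$. This makes $Y=\bigsqcup Y_{b,x}$ a complex orbifold, \'etale over $W$. It is Hausdorff because specialization is injective. The image of specialization consists of the classes with zero periods on the vanishing cycles. Let $Y_d\subset Y$ be the open and closed part of degree $d$.

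\subsection{The virtual class}
Since $H^0(\Sigma,\CO(-P))=0$, the spaces
$$E=\big(H^1(\Sigma,\CO(-P))\otimes_\C V\big)^G$$
form a holomorphic vector bundle on $B$. Let $s(\lambda)$ be the image of $\lambda$ under the natural map $\WT H\to E$.

\begin{lemma}\label{lem:vir}
The section $s$ of $E$ over $Y_d$ is holomorphic. Its zero scheme is $\CM_d$, and its localized Euler class is $[\CM_d]^{\vir}$.
\end{lemma}

\begin{proof}
Consider a family of curves over an analytic space mapping to $Y_d$. Locally on the base, choose a continuous family of maps $f_0$ in the given class. Consider the sheaf of local holomorphic maps $f$ to $T$ which equal $x$ on $P$, together with a lift of $f-f_0$ to $V$ vanishing on $P$. It is a torsor under $\CO(-P)\otimes V$. Its class is a holomorphic section of $E$, compatible with base change. On a single fibre we can trivialize the torsor by locally constant maps $f$, and the resulting \v Cech cocycle represents $\pm\lambda$. So the class is $\pm s$.

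The torsor has a section locally on the base exactly when $s=0$. That section is unique, hence equivariant. This identifies $\CM_d$ with the zero scheme.

The tangent bundle of $T$ is the constant bundle $V$. So the obstruction theory of $\CM_d$ relative to the smooth stack $W$ is given by
$$R\Gamma(\Sigma,f^*TT(-P))^G=E[-1].$$
Since $Y_d\to W$ is \'etale, the relative normal cone of $\CM_d\to W$ is the normal cone $\mathfrak C$ of $\CM_d$ in $Y_d$. Both classes in the statement are obtained by embedding $\mathfrak C$ as a subcone of $E$ and intersecting with the zero section. For any such embedding, the result is the term of the expected dimension in $c(E)\cap\mathrm{Segre}(\mathfrak C)$ \cite[Proposition 6.1 and \S14.1]{Fu}.
\end{proof}

By Serre duality, the real dual of $E$ is the bundle
$$F=\big(\overline{H^0(\Sigma,\omega_\Sigma(P))}\otimes_\C V\big)^G$$
of antiholomorphic $V$-valued differentials with logarithmic poles. Over $B^\circ$, an element $\chi\in F$ has a class $[\chi]\in\WT H^*$, and $\langle\chi,s(\lambda)\rangle=\langle[\chi],\lambda\rangle$. The residues along $P$ give a surjection $\rho:F\to K^*$ over all of $B$. Over $B^\circ$, its kernel $F_0$ is $H^-$, and it carries the Hodge metric $\fh(\chi,\chi)=-Q([\chi],[\chi])$.

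\subsection{Degenerations of the domain}\label{subsec:deg}
Fix $b_0\in B$ and a small chart $U$ around it, with one coordinate $t_e$ for each orbit $e$ of nodes of $\Sigma_{b_0}$. We trivialize $\WT H$ over the sector $U^\circ=\{t_e\ne0,\ 0\le\theta_e<1\}$. Choose a vanishing cycle $\delta_e$ in each orbit, let $r_e$ be the order of its stabilizer, and put
$$a_e\lambda=r_e^{-1/2}\int_{\delta_e}\lambda\in V .$$
This is defined on $H$, $\WT H$ and $\WT H^*$. By the Picard-Lefschetz formula, the logarithm $\mathsf N_e:\WT H^*\to H$ of the monodromy around $t_e=0$ is given by
$$Q(\mathsf N_e\chi,\lambda)=-\omega(a_e\chi,a_e\lambda).$$

Define $I\subset H$ by $I^\perp=\bigcap_e\ker a_e$. It contains the images of the $\mathsf N_e$, and it is isotropic because the vanishing cycles are disjoint. The quotient $I^\perp/I$ is the invariant cohomology of the normalization of $\Sigma_{b_0}$. Choose a rational decomposition
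$$H=I\oplus H'\oplus I',\qquad\lambda=\lambda_0+\lambda_1+\lambda_2,$$
with $I'$ isotropic and $H'=(I\oplus I')^\perp$. Then $|\lambda_2|$ is comparable to $\sum_e|a_e\lambda|$, where norms on these spaces are fixed once and for all.

\begin{lemma}\label{lem:model}
After shrinking $U$, there are a smooth trivialization $F|_U=U\times(F_1\oplus F_2\oplus F_3)$ and a family of linear maps $\sigma:F_1\oplus F_2\oplus F_3\to\WT H^*$, smooth on all of $U$, such that
\begin{equation}\label{eq:orbit}
[\chi]=\sigma\chi+\sum_e(\theta_e-\ell_eJ)\,\mathsf N_e\sigma\chi\quad\text{on }U^\circ .
\end{equation}
They have the following properties.
\begin{enumerate}
\item The maps $\rho\sigma$ and $a_e\sigma$ are constant on $U$, and we write them as $\rho$ and $a_e$. Their common kernel is $F_1$, and $F_0=F_1\oplus F_2$. The map $(\rho,(a_e)_e)$ has the same image on $F_2\oplus F_3$ as on $\WT H^*$. In particular, the periods $a_e$ identify $F_2$ with $I'$.
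\item At $b_0$, the map $\sigma$ sends $F_1$ isomorphically onto a maximal negative definite subspace of $I^\perp/I\cong H'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a node $zz'=t$, a holomorphic family of differentials has the form $(c+z\phi(z)+z'\phi'(z'))\,dz/z$, with $c,\phi,\phi'$ holomorphic in the parameters. Its period on the vanishing cycle is $\pm2\pi ic$. Its integral across the neck is $\pm c\log t$ plus a holomorphic function. Periods over paths which avoid the necks are holomorphic. Taking complex conjugates, tensoring with $V$ and passing to invariants gives \eqref{eq:orbit}.

On $\Sigma_{b_0}$, the residues at the nodes and at $P$ are constrained only by the residue theorem on each irreducible component. These are exactly the relations among the corresponding cycles in $H_1(\Sigma\setminus P)$. So the period map $(\rho,(a_e)_e)$ from $F$ to the space of such periods of $\WT H^*$ is onto at $b_0$, and hence on $U$. A frame adapted to this surjection gives (1). At $b_0$, its kernel consists of the antiholomorphic forms on the normalization, which gives (2).
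\end{proof}

It follows from \eqref{eq:orbit} that
\begin{align}
\langle[\chi],\lambda\rangle&=\langle\sigma\chi,\lambda\rangle-\sum_e\omega\big((\theta_e-\ell_eJ)a_e\chi,\,a_e\lambda\big),\label{eq:pair}\\
\fh(\chi,\chi)&=-Q(\sigma\chi,\sigma\chi)+2\sum_e\ell_e|a_e\chi|^2\qquad(\chi\in F_0).\label{eq:hodge}
\end{align}

For $\lambda\in H$, let $\lambda_1^-$ be the orthogonal projection of $\lambda_1$ to the subspace in Lemma \ref{lem:model} (2). Let $\eta_1\in F_1$ correspond to $2\lambda_1^-$, and put $\eta=\eta_1+\lambda_2\in F_1\oplus F_2$. Define
$$D(\lambda)=Q(\lambda,\lambda)-2Q([\eta],\lambda)+\tfrac12Q([\eta],[\eta]).$$

\begin{lemma}\label{lem:positive}
After shrinking $U$, there is $c>0$ such that on $U^\circ$
$$D(\lambda)\ge c\Big(|\lambda_1|^2+\sum_e\ell_e|a_e\lambda|^2\Big),\qquad\fh(\chi,\chi)\ge c\Big(|\chi_1|^2+\sum_e\ell_e|a_e\chi|^2\Big)$$
for all $\lambda\in H$ and $\chi=\chi_1+\chi_2\in F_0$.
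\end{lemma}

\begin{proof}
Since $Q([\eta],\lambda_0)=Q(\lambda_2,\lambda_0)$, the function $D$ does not depend on $\lambda_0$. Since $a_e\eta=a_e\lambda$, equations \eqref{eq:pair} and \eqref{eq:hodge} give
$$D(\lambda)=\Big[Q(\lambda_1,\lambda_1)-2Q(\sigma\eta,\lambda_1+\lambda_2)+\tfrac12Q(\sigma\eta,\sigma\eta)\Big]+\sum_e\ell_e|a_e\lambda|^2 .$$
The bracket is a quadratic form which is continuous on $U$. At $b_0$ and for $\lambda_2=0$ it equals $Q(\lambda_1,\lambda_1)-2Q(\lambda_1^-,\lambda_1^-)$, which is positive definite. The terms involving $\lambda_2$ are absorbed by the last sum once all $\ell_e$ are large. The same argument applies to \eqref{eq:hodge}.
\end{proof}

\subsection{The virtual class as a lattice sum}
The space $Y_d$ is not compact, so we need a bound in order to use a Gaussian Thom form.

\begin{lemma}\label{lem:growth}
Fix $d$ and a smooth metric on $E$. Over a compact subset of $B$, the set $\{|s|\le R\}\subset Y_d$ is compact. The integral over this set of the absolute value of $s^*\Psi$, for a bounded form $\Psi$ of top degree for $Y_d$ on the total space of $E$ over $W$, grows at most polynomially in $R$.
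\end{lemma}

\begin{proof}
Work over $U^\circ$ and a small chart of $T_0$. Let $\lambda\in Y_{b,x}$ have degree $d$, and let $\lambda_0+\lambda_1+\lambda_2$ be its image in $H$. Since $Q([\eta],[\eta])\le0$, we have $D\le2d+2|\langle\eta,s\rangle|$. By Lemma \ref{lem:positive}, $|\eta|^2\le CD$. Hence $D\le C(1+|s|^2)$, where $C$ denotes constants which may depend on $d$.

The periods $a_e\lambda$ lie in a lattice, so $\ell_e|a_e\lambda|\le C\ell_e|a_e\lambda|^2$. By Lemma \ref{lem:model} (1), the space $\sigma(F_2\oplus F_3)$ has a constant perfect pairing with the preimage of $I$ in $\WT H$. Applying \eqref{eq:pair} to $\chi\in F_2\oplus F_3$ therefore bounds the remaining components of $\lambda$, and we obtain
$$|\lambda|+\sum_e\ell_e|a_e\lambda|^2\le C(1+|s|^2).$$

So only polynomially many sheets $\lambda$ meet $\{|s|\le R\}$. Consider one of them. If $a_e\lambda=0$, the sheet extends in $Y_d$ across $t_e=0$, and \eqref{eq:pair} is smooth in $t_e$. If $a_e\lambda\ne0$, then $\ell_e\le C(1+R^2)$ on the part where $|s|\le R$. This proves compactness. Use the coordinates $t_e$ for $e$ of the first kind and $(\theta_e,\ell_e)$ for $e$ of the second kind. In these coordinates, the volume of that part of the sheet and the derivatives of \eqref{eq:pair} are polynomially bounded in $R$.
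\end{proof}

From now on we use the algebra of Subsection \ref{subsec:berezin} for $F\to B$, with the relations $d\rho(\chi)=0$. Over $B^\circ$, the element
$$\Xi=d[\chi]$$
is closed and takes values in $\ker\rho=H$. Its leading part is $[\xi]$.

Choose over $B$ a smooth splitting $F=F_0\oplus K^*$, a smooth connection $\nabla$ on $F_0$, and a smooth metric $\fh_0$ on $F_0$ with $\fh_0\le\fh$. Such a metric exists by Lemma \ref{lem:positive} and a partition of unity. Let $\chi_0$ be the $F_0$-component of $\chi$, and put
$$\beta_0=\fh_0(\chi_0,\nabla\chi_0),\qquad\beta=\fh(\chi_0,\nabla\chi_0).$$
The leading parts of $d\beta_0$ and $d\beta$ are $\fh_0(\xi,\xi)$ and $\fh(\xi,\xi)$.

\begin{prop}\label{prop:sum}
There is a closed element $\widehat\gamma$, which is a form on $S$ with values in homogeneous polynomials of degree $\dim_\R V_{\bm}-k$ in $\rho(\chi)$, such that for all $d$ and all $u>0$
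$$\int_{[\CM_d]^{\vir}}\gamma\wedge\alpha=\int_{B^\circ}\Bigg(\sum_{\substack{\lambda\in\CL\\ Q(\lambda,\lambda)=2d}}\int^0_{\chi,\xi}\widehat\gamma\,\exp\big(2\pi iQ(\Xi,\lambda)-u\,d\beta_0\big)\Bigg)\wedge\alpha .$$
\end{prop}

\begin{proof}
Add a metric and the flat connection on $K^*$ to $u\fh_0$ and $\nabla$, and let $\Th$ be the resulting form \eqref{eq:thom} for $E$. By Lemma \ref{lem:vir}, the left side equals $\int_{Y_d}s^*\Th'\wedge\gamma\wedge\alpha$, with $\Th'$ as in \eqref{eq:cutoff}. By Lemma \ref{lem:growth}, the integrals of $\Th$, $\zeta$ and $d\zeta$ against bounded forms converge absolutely. Stokes' theorem, with a cutoff at $|s|=R\to\infty$, allows us to replace $\Th'$ by $\Th$.

We now integrate along the fibres of $Y_d\to B^\circ$, and do not yet impose $d\rho(\chi)=0$. On $Y$ we have $d\lambda=\partial(dx)$, so
$$d\langle\chi,s\rangle=\langle d[\chi],\lambda\rangle-\langle\rho(\chi),\partial(dx)\rangle .$$
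The part of $\gamma\wedge\exp(-2\pi i\langle\rho(\chi),\partial(dx)\rangle)$ of top degree in $dx$ is a volume form of $T_0$ times an element $\widehat\gamma$ of the stated type. Since $V_{\bm}$ maps onto $K$, integration over $x\in T_0$ and summation over $Y_{b,x}$ amount to summation over $\CL$ and integration over the cosets of $K$, up to a constant independent of $b$ and $d$. By Fourier inversion, the integral over $K$ imposes $d\rho(\chi)=0$. This removes the added term in the exponent of $\Th$ and leaves the stated formula, after the constants are absorbed in $\widehat\gamma$. The element $\widehat\gamma$ is closed because $\gamma$ is closed and $d\rho(\chi)=0$.
\end{proof}

\section{The generating series of Gromov-Witten classes}\label{sec:series}

In this section, we prove Proposition \ref{prop:main}. The smooth metric $\fh_0$ computes the virtual class, while the singular metric $\fh$ leads to a modular form. We compare the two by Stokes' theorem.

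\subsection{Theta forms}
Let $\CR_0$ be the algebra of elements over $B^\circ$ which, near each point of $B$, are polynomials in the $\ell_e$ and $d\ell_e$ with coefficients smooth on $B$. Define $\CR$ in the same way, allowing also the components of $d\theta_e\cdot a_e\xi$ as generators. Here $a_e\xi=d(a_e\chi)$. Both algebras are stable under $d$. By \eqref{eq:hodge}, $\beta\in\CR_0$.

In the frame of Lemma \ref{lem:model}, put $\WT\Xi=d(\sigma\chi)$. This element is smooth on $U$, takes values in $H$, and satisfies $a_e\WT\Xi=a_e\xi$. Differentiating \eqref{eq:orbit}, and using that $I$ is isotropic, we find
\begin{align}
Q(\Xi,\lambda)&=Q(\WT\Xi,\lambda)-\sum_e\omega\big(d((\theta_e-\ell_eJ)a_e\chi),\,a_e\lambda\big),\label{eq:Xil}\\
Q(\Xi,\Xi)&=Q(\WT\Xi,\WT\Xi)-2\sum_e\omega\big(d\theta_e\,a_e\chi-d(\ell_eJa_e\chi),\,a_e\xi\big).\label{eq:XiXi}
\end{align}
In the second line we also used $\omega(a_e\xi,a_e\xi)=0$. Thus
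$$\CH=-Q(\Xi,\Xi)$$
is a closed element of $\CR$ with leading part $\fh(\xi,\xi)$. The essential feature of these formulas is that $d\theta_e$ always comes multiplied by $a_e\lambda$ or $a_e\xi$.

For $\Phi,\CS\in\CR$, where $\CS$ is even and its leading part is a positive definite form $\fh'(\xi,\xi)$, define
$$\Theta_\tau[\Phi,\CS]=\sum_{\lambda\in\CL}\int^0_{\chi,\xi}\Phi\,\exp\big(\pi i\tau Q(\lambda,\lambda)+2\pi iQ(\Xi,\lambda)-\CS\big).$$
Suppose that $\fh'\le\frac{\pi}{2y}\fh$. Then the Gaussian integral over $\xi$ bounds the term of $\lambda=\lambda^++\lambda^-$ by a polynomial times $\exp(-\pi y(Q(\lambda^+,\lambda^+)-Q(\lambda^-,\lambda^-)))$. So the series converges on $B^\circ$, locally uniformly with all derivatives. It has period $N$ in $\tau$. If $d\CS=0$, then
\begin{equation}\label{eq:dtheta}
d\,\Theta_\tau[\Phi,\CS]=\Theta_\tau[d\Phi,\CS].
\end{equation}

\subsection{Estimates along the boundary}

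\begin{lemma}\label{lem:tame}
Fix finitely many elements of $\CR$, and let $\kappa\ge1$. Let $\Phi$ and $\CS$ be linear combinations of them with coefficients bounded by $\kappa$, with $\CS$ as above. Suppose that $\kappa^{-1}\le y\le\kappa$ and $\fh'\le\frac\pi{2y}\fh$, and that one of the following holds:
\begin{itemize}
\item[(a)] the fixed elements lie in $\CR_0$, and $\fh'\ge\kappa^{-1}\fh_0$;
\item[(b)] $\fh'\ge\kappa^{-1}\fh$.
\end{itemize}
Then $\Theta_\tau[\Phi,\CS]$ is tame. The charts and the exponent $A$ in \eqref{eq:tame} can be chosen independently of $\Phi,\CS,\tau,\kappa$, with $C$ and $c^{-1}$ bounded by a polynomial in $\kappa$.
\end{lemma}

\begin{proof}
We may assume $|\re\tau|\le N$, and we work on the sector $U^\circ$ of Subsection \ref{subsec:deg}. The set $\CL$ is a finite union of cosets of $M_0\oplus M_1\oplus M_2$, for suitable rational lattices $M_0\subset I$, $M_1\subset H'$ and $M_2\subset I'$. It suffices to treat one coset. Write $\xi=\xi_1+\xi_2$, with $\xi_2\in F_2=I'$.

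Since $a_e\Xi=a_e\xi$, we have $Q(\Xi,\lambda_0)=Q(\xi_2,\lambda_0)$ exactly. So $\lambda_0$ enters the integrand only through the factor
$$\exp\big(2\pi iQ(\xi_2+\tau\lambda_2,\lambda_0)\big).$$
The rest of the integrand is a polynomial times a Gaussian in $\xi$. We extend it holomorphically to $\xi\in F_0\otimes_\R\C$, so that contours may be translated. Poisson summation over $\lambda_0$ then replaces the sum over $\lambda_0$ and the integral over $\xi_2$ by a sum over the values
$$\xi_2=\mu-\tau\lambda_2,\qquad\mu\in M_0^\vee\subset I',$$
with coefficients of constant modulus.

The term indexed by $(\lambda_1,\lambda_2,\mu)$ has the form $\int_{F_1}p\,e^{\phi}\,d\xi_1$, where
$$\phi=\pi i\tau Q(\lambda_1,\lambda_1)+2\pi iQ([\xi],\lambda_1+\lambda_2)-\fh'(\xi,\xi).$$
The factor $p$ comes from $\Phi$ and from the nilpotent part of the exponent. It is a polynomial of bounded degree in $\xi,\lambda_1,\lambda_2,\theta_e,\ell_e,d\ell_e,d\theta_e$, with coefficients smooth on $U$. By \eqref{eq:Xil} and the definition of $\CR$, each explicit factor $d\theta_e$ in $p$ is multiplied by a component of $a_e\lambda$ or, in case (b) only, of $a_e\xi=a_e\mu-\tau a_e\lambda$.

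Translate the contour of $\xi_1$ to $\operatorname{Im}\xi_1=-y\eta_1$. Then $\xi=\xi'-iy\eta$, where $\xi'$ is real and $\xi_2'=\mu-(\re\tau)\lambda_2$. Using $\fh'\le\frac\pi{2y}\fh$, we get
\begin{align*}
\re\phi&=-\pi yQ(\lambda_1,\lambda_1)+2\pi yQ([\eta],\lambda_1+\lambda_2)+y^2\fh'(\eta,\eta)-\fh'(\xi',\xi')\\
&\le-\pi yD(\lambda)-\fh'(\xi',\xi').
\end{align*}
Now apply Lemma \ref{lem:positive}. Since $\re\tau$ is bounded, part of the term $\sum\ell_e|a_e\lambda|^2$ can be used to replace $\xi_2'$ by $\mu$. In case (a) this gives
$$\re\phi\le-\frac{c_0}{\kappa}\Big(|\xi_1'|^2+|\lambda_1|^2+|\mu|^2+\sum_e\ell_e|a_e\lambda|^2\Big),$$
with $c_0>0$ independent of $\kappa$. In case (b) we may add $\sum_e\ell_e|a_e\mu|^2$ inside the bracket.

The vectors $a_e\lambda$ and $a_e\mu$ lie in a fixed discrete set. Hence a term in which $d\theta_e$ occurs explicitly carries a factor $\exp(-c_1\ell_e/\kappa)$, taken from half of the exponent. This holds simultaneously for all such $e$. Any other occurrence of $d\theta_e$ comes from a smooth coefficient and carries the factor $|t_e|$. The other half of the exponent makes the integral over $\xi_1'$ and the sum over $(\lambda_1,\lambda_2,\mu)$ converge, with a bound polynomial in $\kappa$ and the $\ell_e$. This is \eqref{eq:tame}.
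\end{proof}

We may therefore define
$$\mathcal I_\tau[\Phi,\CS]=\int_{B^\circ}\Theta_\tau[\Phi,\CS]\wedge\alpha .$$

\begin{lemma}\label{lem:homotopy}
Let $\Phi$ be closed, and let $\beta_\epsilon$, $0\le\epsilon\le1$, be a line segment of odd elements. Suppose that $\Phi$ and $\beta_\epsilon$ lie in $\CR_0$ and that $\CS=d\beta_\epsilon$ satisfies the inequalities of Lemma \ref{lem:tame} in case {\rm(a)}, or that they lie in $\CR$ and the inequalities of case {\rm(b)} hold. Then $\mathcal I_\tau[\Phi,d\beta_\epsilon]$ does not depend on $\epsilon$.
\end{lemma}

\begin{proof}
Put $\dot\beta=\partial_\epsilon\beta_\epsilon$. By \eqref{eq:dtheta},
$$\partial_\epsilon\Theta_\tau[\Phi,d\beta_\epsilon]=-\Theta_\tau[d\dot\beta\cdot\Phi,d\beta_\epsilon]=-d\,\Theta_\tau[\dot\beta\,\Phi,d\beta_\epsilon].$$
All these theta forms are tame, uniformly in $\epsilon$. So we may differentiate under the integral and apply Lemma \ref{lem:stokes}.
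\end{proof}

\subsection{The modular completion}
Put
$$\widehat{\mathcal I}(\tau)=\mathcal I_\tau\Big[\widehat\gamma,\frac{\pi}{2y}\CH\Big].$$

\begin{prop}\label{prop:modular}
The function $\widehat{\mathcal I}$ transforms with weight $w$ under $\Gamma(N)$, and under $\SL_2(\Z)$ in case {\rm(B)}. It is bounded by a polynomial in $y+y^{-1}$.
\end{prop}

\begin{proof}
The bound follows from case (b) of Lemma \ref{lem:tame}. We check the transformation law for the theta form at each point of $B^\circ$.

Write $\Xi=[\xi]+\nu^++\nu^-$, where $\nu^\pm$ take values in $H^\pm$ and are linear in $\chi$ with one-forms as coefficients. Since $[\xi]$ ranges over $H^-$, a translation of $\xi$ removes $\nu^-$. The integral over $\xi$ is then
$$\int_{H^-}\exp\Big(2\pi iQ(\xi,\lambda^-)+\frac\pi{2y}Q(\xi,\xi)\Big)d\xi=C\,y^{p_-}\exp\big(2\pi yQ(\lambda^-,\lambda^-)\big),$$
with $C$ independent of $\tau$ and $\lambda$. Let $\Delta$ be the Laplacian of $H^+$. We have
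$$\exp\Big(2\pi iQ(\nu^+,\lambda^+)+\frac\pi{2y}Q(\nu^+,\nu^+)\Big)=e^{-\Delta/8\pi y}\exp\big(2\pi iQ(\nu^+,\lambda^+)\big).$$
Let $p(\lambda^+)$ be the coefficient of the top monomial in $\chi$ of $\widehat\gamma\exp(2\pi iQ(\nu^+,\lambda^+))$. This form-valued polynomial does not depend on $\tau$. Since $\nu^+$ is linear in $\chi$, it is homogeneous of degree
$$\operatorname{rank}_\R F-\deg\widehat\gamma=(2p_-+\dim_\R K)-(\dim_\R V_{\bm}-k)=2p_-+k-\dim_\R V_0 .$$

So the theta form is $C$ times a finite sum of the series \eqref{eq:siegel} of the Appendix, one for each coset of $M$ in $\CL$. By Proposition \ref{prop:borcherds} and Lemma \ref{lem:level}, it transforms under the stated group with weight $p_++p_-+k-\dim_\R V_0$. This equals $w$ by \eqref{eq:euler}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
The element $\CB=\CH-d\beta\in\CR$ is closed, and its leading part is zero. Hence it is nilpotent. Expanding $\exp(-\frac\pi{2y}\CB)$ gives a finite sum
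\begin{equation}\label{eq:expansion}
\widehat{\mathcal I}(\tau)=\sum_{j\ge0}\frac1{j!}\Big(-\frac\pi{2y}\Big)^jf_j(\tau),\qquad f_j(\tau)=\mathcal I_\tau\big[\widehat\gamma\,\CB^j,\,u\,d\beta\big],
\end{equation}
where $u=\pi/2y$. By case (b) of Lemma \ref{lem:homotopy}, the value of $f_j(\tau)$ is the same for all $u\in(0,\pi/2y]$. For fixed $u$, the integrand is holomorphic in $\tau$ on $\{y<\pi/2u\}$, and it is locally uniformly dominated by an integrable function. So each $f_j$ is holomorphic on the upper half plane.

The bound in Proposition \ref{prop:modular} implies polynomial growth at every cusp. Thus $\widehat{\mathcal I}$ is an almost holomorphic modular form, and $f_0$ is a quasimodular form of weight $w$.

It remains to identify $f_0$. The elements $\widehat\gamma$, $\beta$ and $\beta_0$ lie in $\CR_0$, and $\fh_0\le\fh$. We apply case (a) of Lemma \ref{lem:homotopy} to the segment from $u\beta$ to $u\beta_0$ and obtain
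$$f_0(\tau)=\mathcal I_\tau[\widehat\gamma,u\,d\beta_0]\qquad(y\le\pi/2u).$$
The tame bound is uniform in $\re\tau$, so the Fourier coefficients of $f_0$ can be computed under the integral over $B^\circ$. The coefficient of $q^d$ selects the vectors with $Q(\lambda,\lambda)=2d$. By Proposition \ref{prop:sum}, it equals $\int_{[\CM_d]^{\vir}}\gamma\wedge\alpha$. This proves Proposition \ref{prop:main}, and with it Theorems \ref{thm:main1} and \ref{thm:main2}. \qed

\section{Further applications : the small quantum product}

In this section, we prove Theorem \ref{thm:main3} and compare it with \cite{HS}. A sphere with three markings has no moduli, so no boundary analysis is needed.

\subsection{Classification of orbi-spheres}
The orbifold fundamental group of the domain is generated by positive rotations around the three markings, whose product is $1$. A map to $[V/\Pi]$ consists of a homomorphism from this group to $\Pi$ and an equivariant map $\tilde f$ from the universal cover to $V$, up to the action of $\Pi$. Since the map is representable, the homomorphism is a triple $\boldsymbol\varphi$ with product $1$, and the order of the $i$-th marking is the order of $\varphi_i$. Every triple of elements of finite order with product $1$ arises from such a domain. Its image in $G$ defines the cover $\Sigma$.

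Fix $\boldsymbol\varphi$. For any smooth equivariant $\tilde f$, the form $d\tilde f$ descends to a closed invariant form on $\Sigma$. By Hodge theory we can make it harmonic by adding an equivariant $V$-valued function to $\tilde f$. The harmonic equivariant maps then form an affine space over $V_{\boldsymbol\varphi}$, and they all have the same $\bar\partial\tilde f\in H^-$. By the Riemann-Roch formula for the orbi-bundle associated with $V$,
$$\dim_\C V_{\boldsymbol\varphi}-\dim_\C H^-=h-\sum_i\age(\varphi_i).$$
So $\dim_\C H^-=\sum\age(\varphi_i)-\codim V_{\boldsymbol\varphi}$.

The holomorphic maps with monodromy $\boldsymbol\varphi$ therefore form either the empty set or the quotient of this affine space by $Z(\boldsymbol\varphi)$. The latter is smooth, since its dimension is that of the deformation space $V_{\boldsymbol\varphi}$. It is covered with degree $[Z(\boldsymbol\varphi):\Lambda_{\boldsymbol\varphi}]$ by the torus $V_{\boldsymbol\varphi}/\Lambda_{\boldsymbol\varphi}$, over which the obstruction bundle is trivial with fibre $H^-$. If $H^-\ne0$, the contribution is zero. If $H^-=0$, all the harmonic maps are holomorphic and regular, and they contribute the integral in Theorem \ref{thm:main3}.

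The degree depends only on $\boldsymbol\varphi$, so we may compute it with any equivariant map. The domain is a union of two triangles with vertices at the markings. Send these affinely to the oriented triangles $(v_1,v_2,v_3)$ and $(v_1,\varphi_2v_3,v_2)$. This is compatible with the identifications of the edges, because $\varphi_1\varphi_2v_3=v_3$. The total area is
$$\tfrac12\omega(v_2-v_1,v_3-v_1)+\tfrac12\omega(\varphi_2v_3-v_1,v_2-v_1)=\delta(\boldsymbol\varphi).$$
This proves Theorem \ref{thm:main3}. \qed

\subsection{The product on $QH^*_{orb}(\PP^1_{2,3,6})$}
Let $\zeta=e^{2\pi i/3}$, $\Lambda=\Z[\zeta]$ and $G=\Z_6$, and let $\omega$ give $\C/\Lambda$ area $1$. The Novikov variable of \cite{HS} is then $\mathsf q=q^{1/6}$. We use their notation $\Delta^{a}_2$ and $\Delta^{a}_3$ for the classes of age $a$ at the points of order $3$ and $6$.

Take $\varphi_1$ and $\varphi_2$ to be rotations by $\pi/3$. After conjugation, their centres are $v_1=0$ and $v_2=\lambda\in\Lambda$, and the remaining symmetry group is $\Z_6$. Then $\varphi_3$ has age $2/3$ and centre $v_3=\lambda(2+\zeta)/3$, and $\delta(\boldsymbol\varphi)=|\lambda|^2/3$. The point $v_3$ lies in $\Lambda$ exactly when $3$ divides $|\lambda|^2$. Hence
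\begin{align*}
\langle\Delta_3^{1/6},\Delta_3^{1/6},\Delta_3^{4/6}\rangle_{0,3}&=\frac16\sum_{3\,\mid\,a^2-ab+b^2}\mathsf q^{\,2(a^2-ab+b^2)},\\
\langle\Delta_3^{1/6},\Delta_3^{1/6},\Delta_2^{2/3}\rangle_{0,3}&=\frac16\sum_{3\,\nmid\,a^2-ab+b^2}\mathsf q^{\,2(a^2-ab+b^2)}.
\end{align*}
This is \cite[Conjecture 6.3]{HS}. These two series are also determined by the WDVV equations \cite{KS,SZ}, so their values are not new. Theorem \ref{thm:main3} supplies the direct count of the orbi-spheres with hyperbolic domain $\PP^1_{3,6,6}$.

\subsection{A threefold}
Let $X=[(\C/\Z[\zeta])^3/\Z_3]$, with the scalar action and the product polarization. Let $\Delta$ be the class of age one at the origin. Here the triangles are equilateral, and Theorem \ref{thm:main3} gives
$$\langle\Delta,\Delta,\Delta\rangle_{0,3}=\frac13\Big(\sum_{a,b\in\Z}q^{a^2-ab+b^2}\Big)^3,$$
as in \cite{DFMS,HV}. By Theorem \ref{thm:main1}, the genus $g$ series with $n$ insertions of age one at any of the $27$ fixed points is a quasimodular form of weight $6g-6+3n$ for $\Gamma(18)$, whenever $2g-2+n>0$.

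\section{Appendix : Theta series}

We record the facts used in Proposition \ref{prop:modular}. Let $(M,Q)$ be an even lattice of signature $(2p_+,2p_-)$, and let $M\otimes\R=H^+\oplus H^-$ be an orthogonal decomposition into definite subspaces. For a homogeneous polynomial $p$ of degree $l$ on $H^+$ and $\mu\in M^\vee$, put
\begin{equation}\label{eq:siegel}
y^{p_-}\sum_{\lambda\in\mu+M}\big(e^{-\Delta/8\pi y}p\big)(\lambda^+)\exp\big(\pi i\tau Q(\lambda^+,\lambda^+)+\pi i\bar\tau Q(\lambda^-,\lambda^-)\big).
\end{equation}

\begin{prop}[{\cite[Theorem 4.1]{Bo}}]\label{prop:borcherds}
Suppose that $\frac N2Q(\mu,\mu)\in\Z$ for all $\mu\in M^\vee$. Then \eqref{eq:siegel} transforms with weight $p_+-p_-+l$ under $\Gamma(N)$. If $M$ is unimodular, it does so under $\SL_2(\Z)$.
\end{prop}

The cited theorem says that, without the factor $y^{p_-}$, the vector of these series has weight $(p_++l,\,p_-)$ for the Weil representation of $M^\vee/M$. In even signature, this representation is trivial on $\Gamma(N)$. It is trivial on $\SL_2(\Z)$ if $M$ is unimodular.

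\begin{lemma}\label{lem:level}
The lattice $M=|G|H_\Z$ of Lemma \ref{lem:lattice} is even, and $H_\Z\subset M^\vee$. It satisfies the hypothesis of Proposition \ref{prop:borcherds} with $N=2N_0|G|^2$. In case {\rm(B)} it is unimodular.
\end{lemma}

\begin{proof}
The form $Q_0(\lambda,\lambda')=\int_\Sigma\omega(\lambda\wedge\lambda')$ is even on $H^1(\Sigma;\Lambda)$. The dual lattice is $H^1(\Sigma;\Lambda^\vee)$, on which $Q_0$ takes values in $N_0^{-1}\Z$. Since $Q=Q_0/|G|$, the lattice $M$ is even, and $M^\vee$ is the $Q_0$-dual of $H_\Z$. In particular $H_\Z\subset M^\vee$.

The sublattice $H_\Z\subset H^1(\Sigma;\Lambda)$ is primitive. So every $\mu\in M^\vee$ is the average over $G$ of some $\mu'\in H^1(\Sigma;\Lambda^\vee)$. Then
$$Q(\mu,\mu)=\frac1{|G|^2}\sum_{m\in G}Q_0(\mu',m\mu')\in\frac1{N_0|G|^2}\Z .$$
In case (B) we have $G=1$ and $\Lambda^\vee=\Lambda$, so $M^\vee=M$.
\end{proof}

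\end{document}
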